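\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[letterpaper, margin=1.3in]{geometry}

\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\code}[1]{\ulcorner #1\urcorner}
\newcommand{\img}{\text{``}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}~}
\newcommand{\pt}[1]{\smallskip\noindent\textbf{\textup{#1}}~}
\newcommand{\sect}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{Diamond holds at every inaccessible cardinal unless there is an inner
model with $o(\alpha)=\alpha^{++}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
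\maketitle

\begin{abstract}
For definable classes, $\Diamond_{\mathrm{Ord}}$ follows from global choice.
For arbitrary classes over $\mathrm{V}_\kappa$, with $\kappa$ strongly
inaccessible, the same principle is $\Diamond_\kappa$. Woodin showed that
$\Diamond_\kappa$ can fail, and a cardinal $\kappa$ of Mitchell order
$\kappa^{++}+\kappa^{+}$ suffices for his construction. Theorem A supplies a
lower bound close to this upper bound. It strengthens the bounds of Jensen and
Zeman for Mahlo cardinals, and it applies to every inaccessible cardinal.

\head{Theorem A.}\textit{If $\Diamond_\kappa$ fails for some strongly
inaccessible $\kappa$, then there is an inner model in which some
$\alpha<\kappa$ has Mitchell order $\alpha^{++}$.}

\medskip\noindent In particular, the failure of diamond at an inaccessible
cardinal has strictly greater consistency strength than the failure of the
singular cardinal hypothesis. Theorems B and C are further consequences.

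\head{Theorem B.}\textit{If there is no inner model with
$o(\alpha)=\alpha^{++}$, then $\mathrm{GCH}$ implies $\Diamond_\kappa$ for every
regular $\kappa>\omega_1$.}

\head{Theorem C.}\textit{If $0^{\#}$ does not exist, then every strongly
inaccessible cardinal that is not Mahlo carries a Suslin tree.}
\end{abstract}

\pagebreak

\sect{1.~Introduction \& Preliminaries}

Enayat and Hamkins \cite[Theorem 4.2]{EH} proved that a definable well-ordering
of the universe is all that is needed for the definable version of
$\Diamond_{\mathrm{Ord}}$. They also observed \cite[Remark 4.3]{EH} that this
does not extend to arbitrary classes. If $\kappa$ is inaccessible (by which we
always mean strongly inaccessible), then
$(\mathrm{V}_\kappa,\mathrm{V}_{\kappa+1})$ is a model of Kelley-Morse class
theory with a global well-ordering. Its $\Diamond_{\mathrm{Ord}}$ is Jensen's
$\Diamond_\kappa$, and by a theorem of Woodin this can fail. The present paper
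is about how much large cardinal strength such a failure requires.

Woodin's construction uses Radin forcing. It can be carried out from
$o(\kappa)=\kappa^{++}+\kappa^{+}$, and from
$o(\kappa)=\kappa^{++}+(\kappa^{+})^{2}$ if $\kappa$ is to remain Mahlo; see
Ben-Neria \cite[Section 3]{B}. Golshani \cite{Go} obtains the failure at the
least inaccessible cardinal from a stronger hypothesis. In the other direction,
Jensen showed that the failure of $\Diamond_\kappa$ at a \emph{Mahlo} cardinal
implies that $0^{\#}$ exists. Zeman \cite{Z1} strengthened the conclusion: for
each $\varepsilon<\kappa$, stationarily many $\alpha<\kappa$ have
$o(\alpha)\geq\varepsilon$ in the core model.\footnote{See \cite{B} and
\cite{BZ} for this history. Gitik and Shelah \cite{GS}, discussing the first
inaccessible cardinal, report that Jensen obtained a measurable cardinal as a
lower bound. We know of no published proof of a lower bound that does not assume
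that $\kappa$ is Mahlo.} \emph{We raise the lower bound to
$o(\alpha)=\alpha^{++}$, and we do so for all inaccessible cardinals.} The gap
between this bound and Woodin's hypothesis remains open (Question 5.5).

The proof is by contradiction. Section 2 extracts three combinatorial facts from
core model theory; no fine structure is used after that section. In Section 3 we
show that the failure of diamond makes certain canonical enumerations of sets in
the core model cohere along a stationary set. In Section 4 we show that such
coherence is incompatible with the well-foundedness of the Mitchell order, which
gives Theorem A. Section 5 contains the consequences. We first fix notation and
state the results that we quote.

\head{1.1.~Definitions.}

\pt{(a)}For $T\subseteq\kappa$, the principle $\Diamond_\kappa(T)$ asserts that
there is a sequence $\langle A_\delta:\delta\in T\rangle$ such that
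$\{\delta\in T:X\cap\delta=A_\delta\}$ is stationary for each
$X\subseteq\kappa$. We write $\Diamond_\kappa$ for $\Diamond_\kappa(\kappa)$.

\pt{(b)}$\Sing$ is the class of singular strong limit cardinals. A statement
holds for \textit{all large} members of a subset of $\delta$ if it holds for
those above some ordinal less than $\delta$. We call such an ordinal a
\textit{threshold} for the statement.

\pt{(c)}For a function $f$ and a set $Y$ of ordinals, $f[Y]$ is the set of
values of $f$ at finite sequences from $Y$. An ordinal $\zeta$ is \textit{closed
under} $f$ if $f[\zeta]\subseteq\zeta$. The usual pointwise image is $f\img Y$.
We fix a G\"odel coding $s\mapsto\code{s}$ that maps $\gamma^{<\omega}$
bijectively onto $\gamma$ for each infinite cardinal $\gamma$ of $\mathrm{L}$.

\pt{(d)}$(\dagger)$ is the statement that there is no inner model with
$o(\alpha)=\alpha^{++}$. Officially, it says that there is no set $A$ such that
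$\mathrm{L}[A]\models\exists\alpha\ o(\alpha)=\alpha^{++}$. If $\kappa$ is
inaccessible and $A\in\mathrm{V}_\kappa$ refutes $(\dagger)$ in
$\mathrm{V}_\kappa$, then $A$ also refutes it in $\mathrm{V}$.

\medskip Under $(\dagger)$, we let $K=\mathrm{L}[E]$ be Mitchell's core model
for sequences of measures \cite{M2}, with its canonical well-ordering $<_K$.
Mitchell orders are computed in $K$, and the total measures on $\gamma$ in $K$
are $U(\gamma,\beta)$ for $\beta<o(\gamma)$. The model $K$ satisfies
$\mathrm{GCH}$, and $o(\gamma)<(\gamma^{++})^K$. The ultrapower of $K$ by
$U(\gamma,\beta)$ has the same subsets of $\gamma$ as $K$, and in it $\gamma$
has order $\beta$. We put
\[
\PP_\gamma:=\PP(\gamma)\cap K .
\]

Part (a) of the next theorem combines weak covering \cite{M2} with Gitik's lower
bound for the failure of the singular cardinal hypothesis \cite{G2}. Part (b) is
the portion of Mitchell's covering lemma that we need.\footnote{See
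\cite[Theorem 4.19]{M2}, and \cite[Theorem 1.2 and Section 2]{M1}. Our $X$ is
the set of ordinals below $\delta$ in a covering model. The clause
$\alpha_\zeta,\beta_\zeta\in h[X\cap\zeta]$ corresponds to the existence of weak
supports \cite[Lemma 2.2]{M1}. We make no use of the uniqueness or maximality of
the indiscernibles.}

\head{1.2.~Theorem}(Mitchell, Gitik). \textit{Assume $(\dagger)$, and let
$\delta\in\Sing$.}

\pt{(a)}\textit{$(\delta^+)^K=\delta^+=2^\delta$. In particular $\PP_\delta$ has
order type $\delta^+$ under $<_K$.}

\pt{(b)}\textit{For each $Z\subseteq\delta$ with $|Z|<\delta$ there are a set
$X$ with $Z\subseteq X\subseteq\delta$ and $|X|<\delta$, an ordinal
$\rho<\delta$, and a function $h\in K$ with the following property. Call
$\zeta\in X\setminus\rho$ an \emph{indiscernible} if $\zeta\notin
h[X\cap\zeta]$. To each indiscernible $\zeta$ one can assign
$\alpha_\zeta,\beta_\zeta\in h[X\cap\zeta]$, with $\zeta<\alpha_\zeta\leq\delta$
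and $\beta_\zeta<o(\alpha_\zeta)$, so that for every function $f\in K$, all
large indiscernibles $\zeta$ satisfy}
\begin{equation}
\zeta\in x\iff x\cap\alpha_\zeta\in U(\alpha_\zeta,\beta_\zeta)
\qquad\text{\textit{for all} }x\in f[\zeta].\label{ind}
\end{equation}

We also need Kunen's well-known theorem that allowing $|\delta|$ guesses at
$\delta$ does not weaken diamond.

\head{1.3.~Theorem}(Kunen). \textit{Suppose that $\kappa>\omega$ is regular and
$\Diamond_\kappa(T)$ fails. If $|\mathcal{A}_\delta|\leq|\delta|$ for each
$\delta\in T$, then there are $X\subseteq\kappa$ and a club $C\subseteq\kappa$
such that $X\cap\delta\notin\mathcal{A}_\delta$ for all $\delta\in C\cap T$.}

\sect{2.~Lists of sets in the core model}

We assume $(\dagger)$ throughout this section. The results needed later are
Lemmas 2.1, 2.3 and 2.5. The first two come from the covering lemma.

\head{2.1.~Lemma.}\textit{Suppose that $\delta\in\Sing$, $Z\subseteq\delta$ and
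$|Z|<\delta$. There are $f:\delta^{<\omega}\to\delta$ in $K$ and $I\subseteq
o(\delta)$ with $|I|<\delta$ such that whenever $x\in\PP_\delta$ belongs to
$U(\delta,\beta)$ for all $\beta\in I$, the set $x$ contains all large $\zeta\in
Z$ that are closed under $f$.}

\head{Proof.}Apply Theorem 1.2(b). Let $f(s)=h(s)$ when this is an ordinal below
$\delta$, and let $f(s)=0$ otherwise. If $\zeta\in Z\setminus\rho$ is closed
under $f$, then $h[\zeta]\cap\delta\subseteq\zeta$, so $\zeta$ is an
indiscernible and $\alpha_\zeta=\delta$. Let $I$ consist of the ordinals
$\beta_\zeta$ for these $\zeta$, and apply \eqref{ind} to the constant function
with value $x$.\done

\head{2.2.~Definition.}A \textit{list} is a function $z\in K$ whose domain is a
set of ordinals and whose values are sets of ordinals. It is a
\textit{$\gamma$-list} if its domain and its values are subsets of $\gamma$. For
any function $z$ from ordinals to sets of ordinals, $z|\gamma$ is defined by
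\[
(z|\gamma)(\alpha)=z(\alpha)\cap\gamma\qquad(\alpha\in\gamma\cap\dom z).
\]
A set $A$ of ordinals is \textit{thin} if $\sup(A\cap\theta)<\theta$ for every
inaccessible $\theta$.

\head{2.3.~Lemma.}\textit{Suppose that $A\subseteq\Sing$ is a thin set, and that
$\mathcal{A}_\gamma\subseteq\PP_\gamma$ has size at most $\gamma$ for each
$\gamma\in A$. Then there is a list $z$ such that
$\mathcal{A}_\gamma\subseteq\ran(z|\gamma)$ for all $\gamma\in A$.}

\head{Proof.}We use induction on the order type of $A$. The case of a singleton
follows from Theorem 1.2(a). Two lists can be merged by placing one on the even
ordinals and the other on the odd ordinals. So we may assume that $A$ is
nonempty and has no largest element, and it suffices to handle a final segment
of $A$. Since $A$ is thin, $\delta:=\sup A$ belongs to $\Sing$.

Let $\langle\delta_i:i<\cf\delta\rangle$ be cofinal in $\delta$, and let $z_i$
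be a $\delta_i$-list that works for $A\cap\delta_i$. Let $Z\subseteq\delta$ be
the set of positions of the $z_i$ in $<_K$, and take $X,\rho,h$ from Theorem
1.2(b). For a large regular $\theta$, let $\mathfrak{A}$ be
$(H_\theta^K,\in,<_K)$ with constants for $\delta$, $h$, and the sequence of
measures on cardinals $\leq\delta$. Choose $f\in K$ such that, whenever
$\omega\subseteq Y\subseteq\delta$, the set $f[Y]$ consists of the elements
definable in $\mathfrak{A}$ from parameters in $Y$. By increasing $\rho$ we may
assume that \eqref{ind} holds for this $f$ and all indiscernibles.

Let $\gamma\in A\setminus\rho$. We claim that if $x\subseteq\delta$ lies in
$f[\gamma\cup X]$, then $x\cap\gamma=x'\cap\gamma$ for some $x'\subseteq\delta$
in $f[\gamma]$. Let $\zeta$ be the largest parameter in a definition of $x$, and
suppose that $\zeta\geq\gamma$. By induction on $\zeta$, it is enough to find
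such an $x'$ in $f[\gamma\cup(X\cap\zeta)]$. If $\zeta$ is not an indiscernible,
then $x'=x$ will do. Otherwise write $x=t(\zeta)$, where $t:\delta\to\PP_\delta$
is definable from the remaining parameters, and put
\[
x':=\bigl\{i<\alpha_\zeta:\{\zeta'<\alpha_\zeta:i\in t(\zeta')\}\in
U(\alpha_\zeta,\beta_\zeta)\bigr\}.
\]
This set belongs to $f[\gamma\cup(X\cap\zeta)]$. For $i<\zeta$ the set
$\{\zeta'<\delta:i\in t(\zeta')\}$ is in $f[\zeta]$, so \eqref{ind} gives
$x'\cap\zeta=x\cap\zeta$. This proves the claim.

The claim applies to $x=z_i(\alpha)$ for every $i$ and every
$\alpha\in\gamma\cap\dom z_i$. Hence the list given by
$z(\code{s})=f(s)\cap\delta$ works for $A\setminus\rho$.\done

We next construct canonical lists. Suppose that $\delta\in\Sing$, and that $\MM$
is a level of $K$ with $\rho_{n+1}(\MM)=\delta<\rho_n(\MM)$ for some $n$. We
call such an $\MM$ a \textit{$\delta$-level}. Let $\QQ$ be its $n$-th standard
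reduct and $p$ the standard parameter of $\QQ$. By soundness, $\QQ$ is the
$\Sigma_1$-hull of $\delta\cup\{p\}$. Fix a finite set $w\subseteq\QQ$ that
contains $\delta$ and $p$, and from which the solidity witnesses of $\MM$ are
generated by the canonical Skolem functions. We use condensation in the
following standard form; see \cite[Sections 1.12 and 9.3]{Z2} and \cite{SZ}.

\head{2.4.~Fact.}\textit{With this notation, let $\gamma\leq\delta$ be in
$\Sing$. Let $Y\prec_{\Sigma_0}\QQ$ be in $K$, with $\gamma\cup w\subseteq Y$,
and let $(\bar\QQ,\bar p)$ be the transitive collapse of $(Y,p)$. Suppose that:}

\smallskip\noindent$(i)$ \textit{$\bar\QQ$ is an amenable $J$-structure, and is
the $\Sigma_1$-hull of $\gamma\cup\{\bar p\}$;}

\smallskip\noindent$(ii)$ \textit{if $n=0$, then $\bar\QQ$ is a premouse of the
same kind as $\MM$, and the inverse of the collapse preserves cardinals.}

\smallskip\noindent\textit{Then $\bar\QQ$ and $\bar p$ are the reduct and the
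standard parameter of a $\gamma$-level of $K$.}

\medskip Let us recall why no exceptional cases occur here. The downward
extension of embeddings lemma gives a premouse $\bar\MM$ with reduct $\bar\QQ$
that embeds in $\MM$, and is therefore iterable. The preimages of the solidity
witnesses show that $\bar\MM$ is sound above $\gamma$. It belongs to $K$ and
agrees with $K$ below the cardinal $\gamma$, so it cannot project below
$\gamma$. Thus it is sound, with projectum $\gamma$. Under $(\dagger)$ all
extenders of $K$ are measures, so none of them overlaps the limit cardinal
$\gamma$, and the same is then true of $\bar\MM$. Comparison above $\gamma$ now
shows that $\bar\MM$ is a level of $K$.

The next lemma packages the familiar ingredients of the construction of square
sequences \cite{J,SZ}. It is a version, for lists, of the continuous tree-like
scales that are implicit in Donder, Jensen and Stanley \cite{DJS} and were
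constructed in mice by Adolf and Ben-Neria \cite{AB}. For $\delta$-lists $z$ and
$F$, write $z\leq^*F$ if $\ran(z|\gamma)\subseteq\ran(F|\gamma)$ for all large
$\gamma\in\Sing\cap\delta$.

\head{2.5.~Lemma.}\textit{There are families $\FF_\delta$ of $\delta$-lists, for
$\delta\in\Sing$, with the following properties.}

\pt{(F1)}\textit{The range of each $F\in\FF_\delta$ is an initial segment of
$\PP_\delta$, and distinct members of $\FF_\delta$ have distinct ranges.}

\pt{(F2)}\textit{If $F\in\FF_\delta$, then $F|\gamma\in\FF_\gamma$ for all large
$\gamma\in\Sing\cap\delta$.}

\pt{(F3)}\textit{If $F,G\in\FF_\delta$ and $\ran F\subseteq\ran G$, then
$F\leq^*G$. For each $\delta$-list $z$ there is $G\in\FF_\delta$ with
$z\leq^*G$.}

\pt{(F4)}\textit{Suppose that $\eta<\delta^+$ has cofinality $\omega_1$ and
$J^E_\eta\prec J^E_{\delta^+}$. Then there is a continuous
$\subseteq$-increasing $\omega_1$-sequence of members of $\FF_\delta\cap
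J^E_\eta$ whose union has range $\PP_\delta\cap J^E_\eta$.}

\head{Proof.}Given a $\delta$-level $\MM$, with $\QQ,p,w$ as above, let $g$ be
the canonical $\Sigma_1$ Skolem function of $\QQ$. We code its formula and
ordinal arguments by a single ordinal. Thus, for each infinite cardinal
$\gamma\leq\delta$, the values $g(\alpha,p)$ with $\alpha<\gamma$ make up the
$\Sigma_1$-hull of $\gamma\cup\{p\}$. Put
\[
F_\MM(\alpha):=g(\alpha,p)\cap\delta
\]
for those $\alpha<\delta$ at which $g(\alpha,p)$ is defined, and let
$\FF_\delta$ consist of all the $F_\MM$.

The range of $F_\MM$ is $\PP(\delta)\cap\MM$. Moreover $F_\MM$ belongs to the
reduct of every longer $\delta$-level, which therefore has more subsets of
$\delta$. This gives (F1). If a $\delta$-list $z$ belongs to $\QQ$, then for all
large $\gamma$ it belongs to the hull of $\gamma\cup\{p\}$, and so do its values
at ordinals below $\gamma$. Hence $z\leq^*F_\MM$. This gives (F3), since the
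$\delta$-levels are cofinal in $J^E_{\delta^+}$.

For (F2), let $\gamma\in\Sing\cap\delta$ be so large that the $\Sigma_1$-hull
$Y$ of $\gamma\cup\{p\}$ includes $w$. Then $Y\prec_{\Sigma_1}\QQ$, so Fact 2.4
applies and yields a $\gamma$-level $\bar\MM$. The collapse is the identity on
$\gamma$ and respects the Skolem function, so $F_{\bar\MM}=F_\MM|\gamma$.

For (F4), let $\MM$ be the first $\delta$-level of height at least $\eta$. Then
$\PP(\delta)\cap\MM=\PP_\delta\cap J^E_\eta$, and $\eta$ is either
$(\delta^+)^\QQ$ or the height of $\QQ$. For an ordinal $\tau$ of $\QQ$, let
$g^\tau$ be the part of $g$ that is witnessed below stage $\tau$, and let
$Y_\tau=\{g^\tau(\alpha,p):\alpha<\delta\}$. Each $g^\tau$ is an element of
$\QQ$, so $Y_\tau\cap\eta$ is bounded in $\eta$. The $Y_\tau$ form a continuous
increasing chain with union $\QQ$. Consequently the height of $\QQ$ has
cofinality $\omega_1$.

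For a club of $\tau$, the restriction of $\QQ$ to $\tau$ is amenable, $g^\tau$
is its Skolem function, and $\delta\cup w\subseteq Y_\tau$. Then $Y_\tau$
satisfies $(i)$ of Fact 2.4 with $\gamma=\delta$. Condition $(ii)$ asks that
$Y_\tau$ contain witnesses for certain $\Sigma_1$ statements about its own
elements. Now $Y_\tau$ has size $\delta$ in $\QQ$, and the top measure of $\QQ$,
if there is one, has critical point at least $\delta$. So the witnesses needed
for $Y_\tau$ are bounded in $\QQ$, and they appear in a later $Y_{\tau'}$. Hence
$(ii)$ also holds on a club. Along a club of order type $\omega_1$, the lists
$\alpha\mapsto g^\tau(\alpha,p)\cap\delta$ therefore belong to $\FF_\delta$.
They lie in $\QQ$, hence in $J^E_\eta$, and they increase continuously to
$F_\MM$.\done

\sect{3.~A coherent family of lists from the failure of diamond}

In this section and the next we work under the following assumptions, which will
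turn out to be contradictory.

\begin{quote}
$\kappa$ is inaccessible, $\mathrm{V}_\kappa\models(\dagger)$, $\varepsilon$ is
regular, $\omega_2\leq\varepsilon<\kappa$, and $\Diamond_\kappa(T)$ fails for
$T:=\{\delta\in\Sing\cap\kappa:\cf\delta\geq\varepsilon\}$.
\end{quote}

\noindent From now on $K$ is the core model of $\mathrm{V}_\kappa$, and Theorem
1.2 and Section 2 are applied inside $\mathrm{V}_\kappa$. The goal of this
section is Theorem 3.9.

Fix a large regular $\chi$ and a continuous chain $\langle
N_\nu:\nu<\omega_1\rangle$ of countable elementary submodels of $H_\chi$, with
$\langle N_{\nu'}:\nu'\leq\nu\rangle\in N_{\nu+1}$. We require that $N_0$
contain $\kappa$, $\varepsilon$, $K$, $E$ and
$\langle\FF_\delta:\delta\in\Sing\cap\kappa\rangle$. Let $N$ be the union of the
chain, so that $|N|=\omega_1$. For $Y\subseteq\kappa$, let $N[Y]$ be the union
of the sets $f[Y]$ for functions $f\in N$. This is the least elementary submodel
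of $H_\chi$ that includes $N\cup Y$. Define $N_\nu[Y]$ in the same way, and note
that the map $Y\mapsto N_\nu[Y]$ belongs to $N$. The phrase \textit{almost all
$\nu$} refers to the club filter on $\omega_1$.

\head{3.1.~Definitions.}

\pt{(a)}For $\gamma\in\Sing\cap\kappa$ and $\zeta<\kappa$, let
\[
M(\gamma,\zeta):=N[\gamma\cup\{\gamma,\zeta\}],\qquad
B(\gamma,\zeta):=M(\gamma,\zeta)\cap\PP_\gamma,\qquad
B(\gamma):=B(\gamma,\gamma).
\]
The sets $B_\nu(\gamma,\zeta)$ and $B_\nu(\gamma)$ are defined likewise from
$N_\nu$.

\pt{(b)}$\zeta$ is \textit{low over} $\gamma$ if $B(\gamma,\zeta)=B(\gamma)$.

\pt{(c)}Let $D^*$ be the intersection of the clubs of $\kappa$ that belong to
$N$. Let $\lambda$ be the least inaccessible cardinal in $D^*\cup\{\kappa\}$,
and let $D:=D^*\cap\lambda$.

\pt{(d)}For $\delta\in D$, let $t(\delta):=\sup(N[\{\delta\}]\cap\delta)$.

\medskip The set $B(\gamma,\zeta)$ is an initial segment of $\PP_\gamma$ of
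order type $M(\gamma,\zeta)\cap\gamma^+$. It is the union of the continuous,
strictly increasing chain of initial segments $B_\nu(\gamma,\zeta)$. The range
of any $\gamma$-list in $M(\gamma,\zeta)$ is a bounded subset of
$B(\gamma,\zeta)$. If $\zeta$ is low over $\gamma$, then so is every ordinal in
$M(\gamma,\zeta)\cap\kappa$.

The set $D$ is club in $\lambda$, $D\subseteq\Sing$, and $\min D>\varepsilon$.
If $\delta\in D$ has cofinality greater than $\omega_1$, then $t(\delta)<\delta$
and $D\cap\delta$ is club in $\delta$. Passing from $\kappa$ to $\lambda$ is
what lets us treat Mahlo and non-Mahlo cardinals together.

\head{3.2.~Remark.}Two consequences of elementarity will be used repeatedly. Let
$N\subseteq M\prec H_\chi$.

\pt{(a)}If $\delta\in M$, and a statement with parameters in $M$ has a threshold
below $\delta$, then it has one in $M\cap\delta$.

\pt{(b)}Suppose that $\gamma\in D$ and that $\sigma:=\min(M\cap\kappa\setminus
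\gamma)$ is below $\lambda$. If $C\in M$ is a closed subset of an ordinal
greater than $\sigma$ and $\gamma\in C$, then $\sigma\in C$, because
$\max(C\cap(\sigma+1))\in M\cap[\gamma,\sigma]$. In particular $\sigma\in D$. If
$\sigma>\gamma$, then $M\cap\sigma$ is bounded in $\sigma$. In that case
$\cf\sigma\in M\cap\gamma$, but $\cf\sigma\not\subseteq M$.

\medskip The failure of diamond enters only through the next lemma. The counting
in its proof is that of Silver's theorem on singular cardinals of uncountable
cofinality.

\head{3.3.~Lemma.}\textit{Let $\delta\in D$ with $\cf\delta\geq\varepsilon$.
There are clubs $C_\nu\subseteq\Sing\cap\delta$ of $\delta$, for $\nu<\omega_1$,
each belonging to $N[\{\delta\}]$, such that $\delta$ is low over every
$\gamma\in\bigcap_\nu C_\nu$.}

\head{Proof.}By Theorem 1.2(a) there is a sequence in $N$ of bijections
$r_\gamma:\PP(\gamma)\to\gamma^+$, for $\gamma\in\Sing\cap\kappa$. There is also
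a sequence in $N$ of clubs $c_\sigma\subseteq\Sing\cap\sigma$ of order type
$\cf\sigma$, for $\sigma\in T$. Fix $\nu$. For $\sigma\in T$ and $\gamma\in
c_\sigma$ let
$\varphi_\sigma(\gamma):=N_\nu[\gamma\cup\{\gamma,\sigma\}]\cap\gamma^+$, and
put
\[
\mathcal{A}_\sigma:=\bigl\{x\subseteq\sigma:\{\gamma\in
c_\sigma:r_\gamma(x\cap\gamma)<\varphi_\sigma(\gamma)\}\text{ is stationary in
}\sigma\bigr\}.
\]
To count $\mathcal{A}_\sigma$, choose injections
$i_\gamma:\varphi_\sigma(\gamma)\to\gamma$. For $x\in\mathcal{A}_\sigma$, the
regressive function $\gamma\mapsto i_\gamma(r_\gamma(x\cap\gamma))$ is bounded
below $\sigma$ on a stationary set, and its restriction to that set determines
$x$. Since $\sigma$ is a singular strong limit cardinal, there are only $\sigma$
bounded partial functions from $c_\sigma$ to $\sigma$. So
$|\mathcal{A}_\sigma|\leq\sigma$.

The sequence $\langle\mathcal{A}_\sigma:\sigma\in T\rangle$ is in $N$, so we can
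find in $N$ a set $X$ and a club as in Theorem 1.3. Since $\delta\in D\cap T$,
we have $X\cap\delta\notin\mathcal{A}_\delta$. Hence there is a club
$C_\nu\subseteq c_\delta$ in $N[\{\delta\}]$ on which
$\varphi_\delta(\gamma)\leq r_\gamma(X\cap\gamma)$. The ordinal
$r_\gamma(X\cap\gamma)$ lies in $N[\gamma+1]$, so
$B_\nu(\gamma,\delta)\subseteq B(\gamma)$ for all $\gamma\in C_\nu$.\done

The set $D$ does not belong to $N$, so Lemma 2.3 cannot be applied to it inside
our models. The following lemma provides a substitute.

\head{3.4.~Lemma.}\textit{If $\gamma\leq\delta$ are in $D$, then $\gamma$
belongs to a thin set $A\in N[\{\delta\}]$.}

\head{Proof.}Let $\sigma\geq\gamma$ be least such that $\sigma$ belongs to a
thin set $A\subseteq\kappa$ in $N[\{\delta\}]$. Since $\{\delta\}$ is thin,
$\sigma\leq\delta$. Let $C\in N$ be a club of $\kappa$, which we may assume
contains $0$. The set $\{\max(C\cap(\alpha+1)):\alpha\in A\}$ is thin, because
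the ordinals $\alpha\geq\theta$ contribute at most one point below a given
inaccessible $\theta$. This set lies in $N[\{\delta\}]$ and contains
$\max(C\cap(\sigma+1))\in[\gamma,\sigma]$. By minimality $\sigma\in C$. Thus
$\sigma\in D$, and $\sigma$ is singular.

Suppose that $\sigma>\gamma$. Then $\sup(A\cap\sigma)\leq\gamma<\sigma$. Working
in $N[\{\delta\}]$, choose for each singular cardinal $\alpha\in A$ with
$\sup(A\cap\alpha)<\alpha$ a cofinal set $c_\alpha\subseteq\alpha$ of order type
$\cf\alpha$, with minimum above both $\cf\alpha$ and $\sup(A\cap\alpha)$. Let
$A'$ be the union of these sets. Below an inaccessible $\theta$, only the
ordinals $\alpha\in A\cap\theta$ and $\alpha=\min(A\setminus\theta)$ contribute
to $A'$, and the last of these contributes fewer than $\theta$ points. So $A'$
is thin. But $A'$ meets $[\gamma,\sigma)$, contrary to the choice of
$\sigma$.\done

\head{3.5.~Definition.}Let $\delta\in D$. Property (F4) applies to
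$\eta=N[\delta+1]\cap\delta^+$. The ranges of the resulting lists form a
continuous chain of bounded initial segments of $B(\delta)$ with union
$B(\delta)$, and so do the sets $B_\nu(\delta)$. The two chains agree on a club.
Thus for almost all $\nu$ there is a list
\[
F^\nu_\delta\in\FF_\delta\quad\text{with}\quad\ran F^\nu_\delta=B_\nu(\delta),
\]
and these lists form a continuous increasing chain along a club of $\nu$. We
only consider $F_\delta^\nu$ for $\nu$ in such a club, and we let $F_\delta$ be
the union of the chain. So $\ran F_\delta=B(\delta)$. By (F1), $F^\nu_\delta$ is
determined by $B_\nu(\delta)$, and therefore
\[
F^\nu_\delta\in N[\{\delta\}].
\]

\head{3.6.~Lemma.}\textit{Let $\gamma<\delta$ be in $D$.}

\pt{(a)}$\ran(F_\delta|\gamma)\subseteq B(\gamma,\delta)$.

\pt{(b)}\textit{If $t(\delta)\leq\gamma$, then
$\ran(F_\delta|\gamma)=B(\gamma,\delta)$, and $F^\nu_\delta|\gamma\in\FF_\gamma$
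for almost all $\nu$.}

\pt{(c)}\textit{If $t(\delta)\leq\gamma$ and $\delta$ is low over $\gamma$, then
$F^\nu_\delta|\gamma=F^\nu_\gamma$ for almost all $\nu$. Hence
$F_\delta|\gamma=F_\gamma$.}

\head{Proof.}Part (a) holds because each $F^\nu_\delta|\gamma$ belongs to
$M(\gamma,\delta)$.

The second assertion of (b) follows from (F2) and Remark 3.2(a). For the first,
fix $\nu_0<\omega_1$. By Lemma 3.4 there is a thin $A\subseteq\Sing\cap\delta$
in $N[\{\delta\}]$ with $\gamma\in A$. By Lemma 2.3 and (F3) there is
$G\in\FF_\delta$ such that
\[
B_{\nu_0}(\gamma',\delta)\subseteq\ran(G|\gamma')\quad\text{for all large
}\gamma'\in A.
\]
By elementarity we may take $G\in N[\{\delta\}]$. Then $\ran G\subseteq\ran
F^\nu_\delta$ for some $\nu$, so $G\leq^*F^\nu_\delta$ by (F3). Both thresholds
can be found in $N[\{\delta\}]$, and hence below $\gamma$. Therefore
$B_{\nu_0}(\gamma,\delta)\subseteq\ran(F^\nu_\delta|\gamma)$. As $\nu_0$ was
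arbitrary, (b) follows.

In (c), part (b) shows that the ranges of the lists $F^\nu_\delta|\gamma$ form a
continuous chain of bounded initial segments of $B(\gamma)$ with union
$B(\gamma)$. So for almost all $\nu$, the list $F^\nu_\delta|\gamma$ is a member
of $\FF_\gamma$ with range $B_\nu(\gamma)$. Now apply (F1).\done

The next two lemmas move lowness from one ordinal to another. The second is
proved by a descent in the spirit of Todorcevic's walks on ordinals \cite{T},
with Skolem hulls in place of a $C$-sequence.

\head{3.7.~Lemma.}\textit{Let $\gamma<\sigma<\delta$ be in $D$, with
$t(\delta)\leq\gamma$ and $N[\{\sigma,\delta\}]\cap\sigma\subseteq\gamma$. If
$\delta$ is low over $\gamma$, then $\delta$ is low over $\sigma$.}

\head{Proof.}Suppose that $\delta$ is not low over $\sigma$. By Lemma 3.6(b) and
(F1), there is $\nu$ such that $G:=F^\nu_\delta|\sigma$ belongs to $\FF_\sigma$
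and $B(\sigma)\subseteq\ran G$. By (F3), $F^{\nu'}_\sigma\leq^*G$ for almost all
$\nu'$. Each of these relations has a threshold in $N[\{\sigma,\delta\}]$, and
hence below $\gamma$. Since $t(\sigma)\leq\gamma$, Lemma 3.6(b) gives
\[
B(\gamma)\subseteq
B(\gamma,\sigma)=\ran(F_\sigma|\gamma)\subseteq\ran(G|\gamma).
\]
But $G|\gamma=F^\nu_\delta|\gamma$ belongs to $M(\gamma,\delta)$, so its range
is a proper subset of $B(\gamma,\delta)$. Thus $\delta$ is not low over
$\gamma$.\done

\head{3.8.~Lemma.}\textit{Let $\gamma<\sigma\leq\delta$ be in $D$, and suppose
that $\delta$ is low over $\gamma$. Then there is $\gamma'\in
D\cap[\gamma,\sigma)$ such that $\ran(F_\sigma|\gamma')\subseteq B(\gamma')$.}

\head{Proof.}Let $\delta'\geq\sigma$ be the least ordinal that is low over some
$\gamma'\in D\cap[\gamma,\sigma)$. Fix such a $\gamma'$, and let
$M=M(\gamma',\delta')$. Every ordinal of $M\cap\kappa$ is low over $\gamma'$, so
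$\delta'$ is the least ordinal of $M$ that is at least $\sigma$. Since
$\delta'\leq\delta$, Remark 3.2(b) gives $\delta'\in D$. If $\delta'=\sigma$, we
are done by Lemma 3.6(a).

Suppose that $\delta'>\sigma$, and let $\gamma''=\sup(M\cap\delta')$. By Remark
3.2(b),
\[
\varepsilon<\gamma'<\cf\delta'<\gamma''\leq\sigma .
\]
The ordinal $\gamma''$ lies in every club of $\delta'$ that belongs to $M$.
These include the clubs $C\cap\delta'$ for clubs $C\in N$ of $\kappa$, and the
clubs given by Lemma 3.3 for $\delta'$. So $\gamma''\in D$, and $\delta'$ is low
over $\gamma''$. Since $\cf\delta'<\gamma''$, the model $M(\gamma'',\delta')$ is
cofinal in $\delta'$. It therefore contains an ordinal in $[\sigma,\delta')$,
and this ordinal is low over $\gamma''$. By the minimality of $\delta'$ we must
have $\gamma''=\sigma$.

Thus $t(\delta')\leq\sigma$ and $\delta'$ is low over $\sigma$. By Lemma 3.6(c),
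$F_\sigma=F_{\delta'}|\sigma$. By Lemma 3.6(a),
$\ran(F_\sigma|\gamma')=\ran(F_{\delta'}|\gamma')\subseteq
B(\gamma',\delta')=B(\gamma')$.\done

Lemma 3.3 makes each $\delta$ low over the points of a club that depends on
$\delta$. We can now remove this dependence.

\head{3.9.~Theorem.}\textit{There is a stationary subset $S$ of $\lambda$,
consisting of members of $D$ of cofinality $\varepsilon$, such that for all
$\delta<\delta'$ in $S$:}
\[
t(\delta')<\delta,\qquad\delta'\text{ \textit{is low over} }\delta,\qquad
F_{\delta'}|\delta=F_\delta .
\]

\head{Proof.}By Fodor's lemma there are $\xi<\lambda$ and a stationary set
$S_0\subseteq D$ of ordinals of cofinality $\varepsilon$ with $t(\delta)=\xi$
for all $\delta\in S_0$. Since $\varepsilon>\omega_1$, Lemma 3.3 shows that each
$\delta\in S_0$ is low over unboundedly many members of $D\cap\delta$. Let
\[
R:=\{\gamma\in D:\text{unboundedly many }\delta\in D\text{ are low over
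}\gamma\}.
\]
Given $\zeta<\lambda$, each $\delta\in S_0$ above $\zeta$ is low over some
member of $D\cap(\zeta,\delta)$, and by Fodor's lemma stationarily many $\delta$
use the same one. So $R$ is unbounded in $\lambda$.

\head{Claim.}\textit{If $\xi\leq\zeta\leq\gamma<\delta$, where $\gamma\in R$ and
$\delta\in S_0$, then $\delta$ is low over some member of
$D\cap[\zeta,\gamma]$.}

\medskip Let $\sigma<\delta$ be the least member of $D\setminus\zeta$ over which
$\delta$ is low, and suppose that $\sigma>\gamma$. Some member of $D$ above
$\sigma$ is low over $\gamma$, so Lemma 3.8 gives $\gamma'\in
D\cap[\gamma,\sigma)$ with $\ran(F_\sigma|\gamma')\subseteq B(\gamma')$. By
parts (b) and (c) of Lemma 3.6,
\[
B(\gamma',\delta)=\ran(F_\delta|\gamma')=\ran(F_\sigma|\gamma')\subseteq
B(\gamma').
\]
So $\delta$ is low over $\gamma'$. This contradicts the choice of $\sigma$ and
proves the claim.

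Let $S$ consist of the members of $S_0$ that are limit points of $R$, and let
$\delta<\delta'$ be in $S$. Then $t(\delta')=\xi=t(\delta)<\delta$. Since
$\cf\delta>\omega_1$, there is $\zeta\in[\xi,\delta)$ with
$N[\{\delta,\delta'\}]\cap\delta\subseteq\zeta$. By the claim, $\delta'$ is low
over some member of $D\cap[\zeta,\delta)$. By Lemma 3.7 it is low over $\delta$,
and Lemma 3.6(c) completes the proof.\done

\sect{4.~The diamond principle at inaccessible cardinals}

We keep the assumptions and notation of Section 3. Theorem 3.9 lets us choose
$\delta<\delta'$ in $S$ whose Mitchell orders have the same description. We
shall pass from $\delta'$ down to $\delta$ in finitely many steps, and show that
after the first step the order is always smaller than this description predicts.

By Theorem 3.9 there is a function $F$ from a subset of $\lambda$ to
$\PP(\lambda)$ with $F|\delta=F_\delta$ for all $\delta\in S$. For $\gamma\in D$
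and $\nu<\omega_1$, let
\[
o_\nu(\gamma):=\otp\bigl(N_\nu[\gamma+1]\cap o(\gamma)\bigr)<\gamma^+ .
\]
If $\{(i,j):\code{i,j}\in v\}$ is a reflexive well-ordering, we say that $v$
\textit{codes} its order type, which we denote by $\|v\|$.

For $\delta\in S$, the $<_K$-least code for $o_\nu(\delta)$ in $\PP_\delta$
belongs to $N[\{\delta\}]$. It is therefore $F_\delta(\alpha_\nu)$ for some
$\alpha_\nu<\delta$. The sequence $\langle\alpha_\nu:\nu<\omega_1\rangle$ is
bounded in $\delta$, and $\lambda$ is inaccessible. So we may shrink $S$,
keeping it stationary, to make this sequence independent of $\delta$. Putting
$v_\nu:=F(\alpha_\nu)$, we obtain
\begin{equation}
o_\nu(\delta)=\|v_\nu\cap\delta\|\quad\text{and}\quad v_\nu\cap\delta\in K\cap
N[\{\delta\}]\qquad(\delta\in S,\ \nu<\omega_1).\label{same}
\end{equation}

Now fix $\delta<\delta'$ in $S$, with $\delta$ taken from the club of ordinals
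that have the following closure property:
\begin{equation}
\parbox{0.8\textwidth}{if $\alpha<\delta$, $s\in\delta^{<\omega}$, and
$\code{s^\frown\zeta}\in F(\alpha)$ for some $\zeta$, then the least such
$\zeta$ is below $\delta$.}\label{closed}
\end{equation}

Since $o(\gamma)<(\gamma^{++})^K$, there is a sequence $e\in K\cap N_0$ that
assigns to each infinite $K$-cardinal $\gamma<\kappa$ a partial function
$e_\gamma$ from $\PP_\gamma$ onto $o(\gamma)$.\footnote{More precisely, $e$ is a
definable class of $K$, since $K$ has height $\kappa$. We take $e_\gamma$ to be
the $<_K$-least such function.} For $\gamma\in D$, elementarity gives
$e_\gamma\img B_\nu(\gamma)=N_\nu[\gamma+1]\cap o(\gamma)$. For almost all $\nu$
we can define
\[
x_\nu:=\bigl\{\gamma<\delta':\gamma\text{ is an infinite $K$-cardinal and }
\otp\bigl(e_\gamma\img\ran(F^\nu_{\delta'}|\gamma)\bigr)<\|v_\nu\cap\gamma\|
\bigr\}.
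\]
This set belongs to $K\cap N[\{\delta'\}]$.

Call $\sigma\in D\cap[\delta,\delta']$ \textit{good} if $\delta'$ is low over
$\sigma$. Both $\delta$ and $\delta'$ are good. If $\sigma$ is good, then
$F^\nu_{\delta'}|\sigma=F^\nu_\sigma$ for almost all $\nu$, by Lemma 3.6(c).
Consequently, for good $\sigma<\delta'$ and almost all $\nu$,
\begin{equation}
\sigma\in x_\nu\iff o_\nu(\sigma)<\|v_\nu\cap\sigma\|.\label{member}
\end{equation}

\head{4.1.~Lemma.}\textit{Suppose that $\sigma$ is good, and that
$o_\nu(\sigma)\leq\|v_\nu\cap\sigma\|$ for almost all $\nu$. Then for almost all
$\nu$, we have $x_\nu\cap\sigma\in U(\sigma,\beta)$ for every $\beta\in
N_\nu[\sigma+1]\cap o(\sigma)$.}

\head{Proof.}Take $\nu$ for which the inequality holds and
$F^\nu_{\delta'}|\sigma=F^\nu_\sigma$. Then $x_\nu\cap\sigma$ is defined in $K$
from $e{\restriction}\sigma$, $F^\nu_\sigma$ and $v:=v_\nu\cap\sigma$. Let
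$\beta\in N_\nu[\sigma+1]\cap o(\sigma)$, and let $j$ be the ultrapower
embedding of $K$ by $U(\sigma,\beta)$. We have
$j(F^\nu_\sigma)|\sigma=F^\nu_\sigma$ and $j(v)\cap\sigma=v$. Also
$e':=j(e{\restriction}\sigma)_\sigma$ is a partial function from $\PP_\sigma$
onto $\beta$. It is definable from $\sigma$, $\beta$ and parameters in $N_0$, so
it belongs to $N_\nu[\sigma+1]$. Hence
\[
e'\img\ran F^\nu_\sigma=e'\img B_\nu(\sigma)=N_\nu[\sigma+1]\cap\beta .
\]
This is a proper initial segment of $N_\nu[\sigma+1]\cap o(\sigma)$, so its
order type is less than $o_\nu(\sigma)\leq\|v\|$. Thus $\sigma\in
j(x_\nu\cap\sigma)$.\done

We now define the descent. Start with $\theta_0=0$, and put
\[
M_k:=N[\theta_k\cup\{\delta'\}],\qquad
\sigma_k:=\min(M_k\cap\kappa\setminus\delta),\qquad
\theta_{k+1}:=\cf\sigma_k ,
\]
stopping when $\sigma_k=\delta$. Since $t(\delta')<\delta$, we have
$\sigma_0=\delta'$. By Remark 3.2(b) each $\sigma_k$ is in $D$, and if
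$\sigma_k>\delta$, then $\theta_k<\theta_{k+1}<\delta$. In that case $M_{k+1}$
is cofinal in $\sigma_k$, so $\sigma_{k+1}<\sigma_k$. Hence for some $m\geq1$,
\[
\delta'=\sigma_0>\sigma_1>\dots>\sigma_m=\delta .
\]
Every $\sigma_k$ is good. For $0<k<m$ this follows from Lemma 3.7, because
$\delta'$ is low over $\delta$ and
$N[\{\sigma_k,\delta'\}]\cap\sigma_k\subseteq M_k\cap\sigma_k\subseteq\delta$.

\head{4.2.~Lemma.}\textit{Let $k<m$. If
$o_\nu(\sigma_k)\leq\|v_\nu\cap\sigma_k\|$ for almost all $\nu$, then
$o_\nu(\sigma_{k+1})<\|v_\nu\cap\sigma_{k+1}\|$ for almost all $\nu$.}

\head{Proof.}Write $\sigma=\sigma_k$ and $M=M_k$. Since $\sigma$ is good,
\begin{equation}
M\cap\PP_\sigma\subseteq
B(\sigma,\delta')=B(\sigma)=\ran(F_{\delta'}|\sigma).\label{low}
\end{equation}
There is a function $g\in M$ with $\sigma_{k+1}\in g[\theta_{k+1}]$. The set
$Z:=g[\theta_{k+1}]\cap\sigma$ belongs to $M$ and has size less than $\sigma$.
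Choose $f$ and $I$ in $M$ as in Lemma 2.1 for $\sigma$ and $Z$.

We first check that $\sigma_{k+1}$ is closed under $f$. By \eqref{low}, the set
$\{\code{s^\frown f(s)}:s\in\sigma^{<\omega}\}$ equals
$F^\nu_{\delta'}(\alpha)\cap\sigma$ for some $\nu$ and some $\alpha<\sigma$. By
elementarity we may take $\alpha\in M$, so that $\alpha<\delta$. The set in
question is then $F(\alpha)\cap\sigma$, and \eqref{closed} shows that $\delta$
is closed under $f$. The ordinals below $\sigma$ that are closed under $f$ form
a closed subset of $\sigma$ that belongs to $M_{k+1}$. By Remark 3.2(b), this
subset contains $\sigma_{k+1}$.

Next, $|I|<\sigma$, so $I$ is included in the image under $e_\sigma$ of the set
of $<_K$-predecessors of some $y\in\PP_\sigma$. We may take $y\in M$. By
\eqref{low}, $y\in B_\nu(\sigma)$ for all sufficiently large $\nu$, and for
these $\nu$ we have $I\subseteq N_\nu[\sigma+1]$.

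By Lemma 4.1 and the choice of $f$ and $I$, for almost all $\nu$ the set $x_\nu$
contains all large members of $Z$ that are closed under $f$. As $x_\nu\in M$,
there is a threshold in $M\cap\sigma$, and hence below $\delta$. Therefore
$\sigma_{k+1}\in x_\nu$ for almost all $\nu$, and \eqref{member} gives the
conclusion.\done

The main theorem now follows. It includes Theorem A, by the last sentence of
Definition 1.1(d).

\head{4.3.~Theorem.}\textit{Suppose that $\kappa$ is inaccessible and
$\mathrm{V}_\kappa\models(\dagger)$. Then $\Diamond_\kappa$ holds. Indeed, for
every $\varepsilon<\kappa$ we have
$\Diamond_\kappa(\{\delta\in\Sing\cap\kappa:\cf\delta\geq\varepsilon\})$.}

\head{Proof.}We may increase $\varepsilon$ so that it is regular and at least
$\omega_2$. If the conclusion fails, then we are in the situation of Section 3.
By \eqref{same}, $o_\nu(\sigma_0)=\|v_\nu\cap\sigma_0\|$ for all $\nu$. Applying
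Lemma 4.2 $m$ times, we get $o_\nu(\delta)<\|v_\nu\cap\delta\|$ for almost all
$\nu$. This contradicts \eqref{same}.\done

\sect{5.~Consequences of the diamond principle at inaccessible cardinals}

We begin with the setting of \cite{EH}, in which Theorem 4.3 reads as follows.

\head{5.1.~Corollary.}\textit{Every model of Kelley-Morse class theory of the
form $(\mathrm{V}_\kappa,\mathrm{V}_{\kappa+1})$ satisfies the sentence
``either $\Diamond_{\mathrm{Ord}}$ holds for all classes, or there is an inner
model with $o(\alpha)=\alpha^{++}$''.}

\head{5.2.~Corollary.}\textit{The theory $\mathrm{ZFC}$ $+$ ``$\Diamond_\kappa$
fails for some inaccessible $\kappa$'' proves that $\mathrm{ZFC}$ is consistent
with the failure of the singular cardinal hypothesis.}

\head{Proof.}Theorem 4.3 gives a set model $\mathrm{L}_\kappa[A]$ of
$\mathrm{ZFC}+\exists\alpha\ o(\alpha)=\alpha^{++}$. Gitik \cite{G1} forces the
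failure of the singular cardinal hypothesis from this theory.\done

The next two results are Theorems B and C.

\head{5.3.~Theorem.}\textit{Assume $(\dagger)$ and $\mathrm{GCH}$. Then
$\Diamond_\kappa$ holds for every regular $\kappa>\omega_1$.}

\head{Proof.}Shelah \cite{Sh} proved that $2^\mu=\mu^+$ implies
$\Diamond_{\mu^+}$ for every uncountable $\mu$. Under $\mathrm{GCH}$ the
remaining cardinals are inaccessible, and Theorem 4.3 applies to them.\done

Enayat and Hamkins \cite[Conjecture 3.8]{EH} asked for a definable Suslin tree
of height $\mathrm{Ord}$. For trees of inaccessible height that are Suslin in
the full sense, Theorem 4.3 provides the diamond that Jensen's construction
requires.

\head{5.4.~Theorem.}\textit{If $0^{\#}$ does not exist, and $\kappa$ is
inaccessible but not Mahlo, then there is a $\kappa$-Suslin tree.}

\head{Proof.}Let $C\subseteq\Sing\cap\kappa$ be a club. By Jensen's covering
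theorem its members are singular in $\mathrm{L}$. The global square sequence of
$\mathrm{L}$ assigns to each $\mathrm{L}$-singular limit ordinal $\delta$ a club
$c_\delta\subseteq\delta$ with $\otp c_\delta<\delta$, so that
$c_\gamma=c_\delta\cap\gamma$ at all limit points $\gamma$ of $c_\delta$.

By Theorem 4.3 there is a diamond sequence that guesses subsets of
$\kappa\times\kappa$. For some $\xi$, its $\xi$-th sections form a diamond
sequence on $W:=\{\delta\in C:\otp c_\delta=\xi\}$. Otherwise we could choose a
counterexample $X_\xi$ and a club for each $\xi$, and
$\bigcup_\xi\{\xi\}\times X_\xi$ would not be guessed at any point of $C$ in the
diagonal intersection of these clubs. We may discard from $W$ the ordinals that
are not fixed points of the enumeration of $C$.

Remove the first $\xi+1$ points from each $c_\delta$ of order type greater than
$\xi$. The sequence remains coherent, and no limit point of any $c_\delta$ now
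lies in $W$. For limit points $\delta$ of $C$, replace $c_\delta$ by
$c_\delta\cap C$, or by an $\omega$-sequence cofinal in $C\cap\delta$ if that
intersection is bounded. Pulling back along the enumeration of $C$ gives a
coherent sequence of clubs on all limit ordinals below $\kappa$ whose limit
points avoid $W$. From such a sequence and $\Diamond_\kappa(W)$, with $\kappa$
inaccessible, Jensen's construction \cite[Section 6]{J} produces a
$\kappa$-Suslin tree.\done

Theorem A is not an equiconsistency. By the proof of Corollary 5.2, the failure
of diamond at an inaccessible cardinal is strictly stronger than
$o(\alpha)=\alpha^{++}$, while $o(\kappa)=\kappa^{++}+\kappa^+$ suffices for it.
Our argument stops where it does because it uses the covering lemma for
measures, the singular cardinal hypothesis, and the surjections $e_\gamma$.

\head{5.5.~Question.}\textit{Is the failure of $\Diamond_\kappa$ at an
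inaccessible cardinal equiconsistent with the existence of a cardinal $\kappa$
with $o(\kappa)=\kappa^{++}+\kappa^{+}$?}

\end{document}
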